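\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=black}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BN}{\mathbb N}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fq}{\mathfrak q}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\widetilde{\mathrm{Sp}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
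\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\J}{\mathrm J}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Fourier--Jacobi models of arbitrary index]{Fourier--Jacobi models for real symplectic-metaplectic groups: the case of arbitrary index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend the local Gan--Gross--Prasad theorem of Chen--Chen--Zou from the Weil representation of a quadratic line to that of an arbitrary real quadratic space. For tempered representations, and more generally for all standard modules, we compute the multiplicity exactly. It is non-zero if and only if the enhanced L-parameters satisfy one explicit inequality. The same inequality governs Fourier--Jacobi coefficients of matrix index.
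\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our goal is to determine the Fourier--Jacobi models of arbitrary index for tempered representations of real symplectic and metaplectic groups. The local Gan--Gross--Prasad conjecture \cite{GGP} is the case of scalar index.

\vskip 5pt

Fix a real symplectic space $W$ of dimension $2n>0$ and a non-trivial unitary character $\psi$ of $\BR$. Write $G=\Mp(W)$ for the metaplectic group and $\omega_\psi$ for its smooth Weil representation. The set $\Irr(G)$ of irreducible Casselman--Wallach representations consists of representations of $\Sp(W)$ and of genuine representations. We put $\Lambda_\pi=\BZ$ for the former and $\Lambda_\pi=\frac12+\BZ$ for the latter. An \emph{index} is a non-degenerate real quadratic space $V$, of signature $(p,q)$ and dimension $d=p+q\geq1$. Its Weil representation is $\omega_V=\omega_\psi^{\hot p}\hot\ov\omega_\psi^{\hot q}$. For Casselman--Wallach representations $X,X'$ of $G$ we study
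\[
m_V(X\boxtimes X')=\dim\Hom_G\left(X\hot X'\hot\ov\omega_V,\BC\right)\in\BN\cup\{\infty\}.
\]
For $(p,q)=(1,0)$, the main theorem of C.~Chen, R.~Chen and J.~Zou \cite{CCZ} says that a product of tempered L-packets of $\Sp(W)$ and $\Mp(W)$ contains a single pair with non-zero multiplicity. That multiplicity is one, and the pair is given by local root numbers. For $d\geq2$, many pairs in a packet can contribute, and the multiplicity can be arbitrarily large or infinite.

\vskip 5pt

Our answer uses a step function attached to $\pi\in\Irr(G)$. Let $(\phi_\pi,\eta_\pi)$ be the enhanced L-parameter of $\pi$, normalized by $\psi$ as in \cite{GGP,CCZ}. For $z\in\frac12\BN$, let $D_z$ be the representation of the Weil group of $\BR$ induced from $w\mapsto(w/\ov w)^z$, so that $D_0=1\oplus\sgn$. For $0\leq z\in\Lambda_\pi$, let $k_z$ be the largest $k$ with $D_z^{\oplus k}\subset\phi_\pi$. If $k_z>0$, let $a_z$ be the element of the component group which acts by $-1$ on one copy of $D_z$. Set
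\[
s_z=(-1)^{\sum_{y>z}k_y}\,\eta_\pi(a_z),\qquad h_\pi(t)=\sum_{z>t,\ k_z\text{ odd}}s_z\quad(t\geq0).
\]
The \emph{profile} of $\pi$ is the even set-valued function on $\BR$ given, for $t\geq0$, by
\[
H_\pi(t)=\begin{cases}\{h_\pi(t),\,h_\pi(t)+s_t\}&\text{if $t\in\Lambda_\pi$ and $k_t>0$,}\\ \{h_\pi(t)\}&\text{otherwise.}\end{cases}
\]
Sums and differences of sets are taken elementwise. Let $I(\pi)$ be the standard module with Langlands quotient $\pi$. Thus $I(\pi)=\pi$ if $\pi$ is tempered, or more generally if its L-parameter is generic. Our main result is the following.

\begin{thm}\label{main}
Let $V$ be any index, and let $\pi,\pi'\in\Irr(G)$ satisfy $\Lambda_{\pi'}=\Lambda_\pi+\frac d2$. Put $m=m_V(I(\pi)\boxtimes I(\pi'))$.
\begin{enumerate}
\item \textbf{Multiplicity formula:} Let $\epsilon_1,\dots,\epsilon_d$ be $p$ signs $+1$ and $q$ signs $-1$, in any order. Then $m$ is the number of sequences $\pi^\vee=\pi_0,\pi_1,\dots,\pi_d=\pi'$ in $\Irr(G)$ such that $\pi_1,\dots,\pi_{d-1}$ are tempered, $\Lambda_{\pi_j}=\Lambda_\pi+\frac j2$, and
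\[
H_{\pi_j}(t)-H_{\pi_{j-1}}(t)\subset\{0,\epsilon_j\}\qquad(t\in\BR,\ 1\leq j\leq d).
\]
\item \textbf{Non-vanishing criterion:} We have $m\neq0$ if and only if
\begin{equation}\label{ineq}
H_\pi(t)+H_{\pi'}(t')\subset[-q,p]\qquad\text{whenever }|t-t'|<d/2.
\end{equation}
\item \textbf{Infinite multiplicity:} If $d\geq2$ and $m\neq0$, then $m=\infty$ unless $V$ is definite and $\sum_zk_z=n$ for both $\pi$ and $\pi'$.
\end{enumerate}
\end{thm}

If $\Lambda_{\pi'}\neq\Lambda_\pi+\frac d2$, the multiplicity vanishes trivially. For $d=1$, condition \eqref{ineq} is the epsilon dichotomy of \cite{CCZ}; see Proposition~\ref{scalar}. The count in (1) is purely combinatorial, by Lemma~\ref{profiles}.

\vskip 5pt

To illustrate the theorem, orient Harish-Chandra parameters so that the weights of $\omega_\psi$ are positive. A discrete series with parameter $(\lambda_1,\dots,\lambda_n)$ then has $h_\pi(t)=\sum_{|\lambda_i|>t}\sgn(\lambda_i)$; this description is not needed in the proofs. Take $n=2$ and $V$ positive definite. Let $\pi^\vee$ and $\pi'$ be the large discrete series with parameters $(\lambda_1,-\lambda_2)$ and $(\lambda_1+\frac d2+i,\,-\lambda_2+\frac d2+j)$, where $i,j\in\BN$ and $\lambda_1>\lambda_2>\frac d2+j$. Then
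\[
m_V(\pi\boxtimes\pi')=\binom{i+d-1}{d-1}\binom{j+d-1}{d-1}.
\]

\vskip 5pt

We also treat Fourier--Jacobi coefficients of matrix index. Suppose that $d\leq n$, and write $W=E\oplus W'\oplus E^*$ with $E$ isotropic of dimension $d$. Let $U_E$ be the unipotent radical of the stabilizer of $E$, and put $G'=\Mp(W')$. An isomorphism $E\cong V$ defines a character of the center of $U_E$. Let $\omega^\J_V$ be the Heisenberg--Weil representation of $G'\ltimes U_E$ with this central character. For representations $X$ of $G$ and $X'$ of $G'$, put
\[
m^\J_V(X\boxtimes X')=\dim\Hom_{G'\ltimes U_E}\left(X\hot X'\hot\ov\omega^\J_V,\BC\right).
\]

\begin{thm}\label{mainJ}
Let $\pi\in\Irr(G)$ and $\pi'\in\Irr(G')$ satisfy $\Lambda_{\pi'}=\Lambda_\pi+\frac d2$. Then $m^\J_V(I(\pi)\boxtimes I(\pi'))\neq0$ if and only if \eqref{ineq} holds.
\end{thm}

When a standard module is reducible, we obtain for its Langlands quotient only an upper bound and a necessary condition. The condition is not sufficient there, as one sees by pairing the trivial representation with a tempered principal series for $d=1$. We do not solve the branching problem for all Langlands quotients, and we do not decompose the multiplicity space under $\mathrm O(V)$.

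\vskip 5pt

The closest earlier results are the following.
\begin{itemize}
\item For \textbf{scalar index}, uniqueness is due to Sun--Zhu and Liu--Sun \cite{SZ,LS}. The tempered equal rank case of the conjecture is \cite{CCZ}. The multiplicity formula of C.~Chen \cite{Ch} extends it to standard modules and to the other coranks. We use these theorems as input.
\item \textbf{Sign patterns} were used by H.~He \cite{He} to express the conjecture for discrete series of $\mathrm U(p,q)$. The profile records the partial sums of such a pattern. Inequality \eqref{ineq} is modelled on Weyl's bound for the change in inertia of a Hermitian form under a perturbation of signature $(p,q)$.
\item \textbf{Compositions} of Gan--Gross--Prasad functionals were used by Jiang--Liu--Zhang \cite{JLZ} to construct generalized Whittaker models; see also \cite{CJLZ}. Our lower bound rests on the same idea, and the case $W'=0$ of Theorem~\ref{mainJ} is related to their study of wavefront sets. For $d\geq2$ we know of no earlier matching upper bound valid for all tempered representations in arbitrary rank.
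\end{itemize}

\vskip 5pt

We now describe the method. The difficulty in the upper bound is that $\pi\hot\ov\omega_\psi$ has infinite length. A functional need not factor through an irreducible quotient of it, let alone a tempered one. We pass to Harish-Chandra modules and use three facts:
\begin{itemize}
\item functionals which factor through an intermediate module of finite length separate points;
\item unless that module is a sum of discrete series, it and its dual receive maps from standard modules with opposite step functions;
\item for scalar index, algebraic functionals are continuous, so that \cite{CCZ,Ch} apply to them.
\end{itemize}
The second fact adapts Langlands' argument with extremal exponents, in the spirit of \cite{Fr}. The third is analogous to the theorem of van den Ban--Delorme for symmetric pairs \cite{BD}; see \cite{Li2,Ja} for non-symmetric pairs. We prove the case we need by expressing functionals as derivatives of an open orbit integral, a device familiar from Eisenstein series. Finally, an interpolation lemma for step functions leads from (1) to (2).

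\vskip 5pt

Section~\ref{sec:LLC} contains the properties of profiles, and Section~\ref{sec:GGP} rewrites the scalar case in their terms. Section~\ref{sec:tools} develops the tools. We prove the upper bound in Section~\ref{sec:upper}, and we finish the proofs of both theorems in Section~\ref{sec:exist}.

\subsection*{Notation}
We write $\BN=\{0,1,\dots\}$ and $0\cdot\infty=0$. Let $K\subset G$ be the preimage of $\mathrm U(n)$, let $\Fg=\Fk\oplus\Fp$ be the complexified Cartan decomposition, and let $Z$ be the center of $U(\Fg)$. Fix a minimal parabolic subgroup $P_0=M_0A_0N_0$; the group $M_0$ is finite abelian. Induction is normalized. Harish-Chandra modules have finite length, which is automatic for admissible $Z$-finite modules.

We use one letter for a Harish-Chandra module and its Casselman--Wallach globalization. The symbol $\otimes$ refers to the former and $\hot$ to the latter. Globalization is an exact equivalence \cite[Ch.~11]{Wa}. A continuous invariant pairing between a smooth Fr\'echet representation $Y$ of moderate growth and a Casselman--Wallach representation $X$ amounts to a continuous intertwining map $Y\to X^\vee$.

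Conjugation by the similitude $\mathrm{diag}(1_n,-1_n)$ defines the MVW-involution (see \cite[\S4.3]{CCZ}). It preserves $P_0$, fixes $A_0$, and exchanges $\omega_\psi$ with $\ov\omega_\psi$ and $I(\pi)$ with $I(\pi^\vee)$. If $V$ is a line of sign $\epsilon$, we write the subscript $\epsilon$ in place of $V$.

\section{Local Langlands correspondence}\label{sec:LLC}

In this section we collect what we need from the correspondence and translate it into statements about profiles.

\subsection{Enhanced L-parameters}
We follow \cite[\S\S10--11]{GGP} and \cite[\S2]{CCZ}. In the genuine case the correspondence is that of Adams--Barbasch \cite{AB}. We use three standard properties.
\begin{itemize}
\item[(L1)] The elements $a_z$ with $k_z>0$ form a basis over $\BZ/2\BZ$ of the component group. Each character of this group corresponds to one member of the packet.
\item[(L2)] Every standard module is a direct summand of a representation
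\begin{equation}\label{gps}
\Ind_P^G(\delta e^\nu)=\delta_1|\det|^{\nu_1}\times\dots\times\delta_r|\det|^{\nu_r}\rtimes\delta_0,\qquad\nu_1\geq\dots\geq\nu_r\geq0.
\end{equation}
Here $\delta_1,\dots,\delta_r$ are unitary discrete series of $\GL_1(\BR)$ or $\GL_2(\BR)$, and $\delta_0$ is a discrete series of some $\Mp(W_0)$. This representation is a direct sum of standard modules $I(\sigma)$ with Langlands exponent $\nu$. Each $\sigma$ has a parameter of the form $\rho\oplus\phi_{\delta_0}\oplus\rho^\vee$, and $\eta_\sigma$ extends $\eta_{\delta_0}$. The character $\eta_\sigma$ is that of the tempered part of the Langlands data of $\sigma$.
\item[(L3)] The contragredient $\pi^\vee$ has the same numbers $k_z$ as $\pi$, and $\eta_{\pi^\vee}(a_z)=-\eta_\pi(a_z)$.
\end{itemize}
For $\Sp(W)$, property (L3) is Kaletha's formula \cite[Theorem 4.9]{Ka}, whose sign is $\det D_z(-1)=-1$. In the genuine case, passing to $\pi^\vee$ amounts to replacing $\psi$ by $\ov\psi$. This twists $\phi_\pi$ by $\sgn$ and multiplies $\eta_\pi(a_z)$ by $\varepsilon(D_z,\psi)\varepsilon(D_z\otimes\sgn,\psi)\sgn(-1)=-1$; see \cite[\S11]{GGP} and \cite{AB,Li1}.

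\subsection{Profiles}
Let $\Lambda$ be $\BZ$ or $\frac12+\BZ$. A \emph{$\Lambda$-profile} is an even function $H$ from $\BR$ to subsets of $\BZ$ such that:
\begin{itemize}
\item $H$ is a constant singleton on each component of $\BR\setminus\Lambda$, and equals $\{0\}$ near infinity;
\item for $z\in\Lambda$, the set $H(z)$ consists of one integer or two consecutive integers, and it contains the values on both sides of $z$.
\end{itemize}
A point with $\#H(z)=2$ is a \emph{jump} if the values on its two sides differ, and a \emph{spike} otherwise. Counting on all of $\BR$, we define the \emph{length}
\[
l(H)=\tfrac12\#\{\text{jumps}\}+\#\{\text{spikes}\}\in\BN.
\]
Thus $2l(H)$ is the total variation of a path which runs through the graph of $H$ and visits every spike. A profile without spikes is \emph{reduced}. Erasing the spikes of $H$ gives a reduced profile $H^\circ$, with $H^\circ(t)\subset H(t)$.

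\begin{lem}\label{profiles}
\begin{enumerate}
\item $H_\pi$ is a $\Lambda_\pi$-profile, $l(H_\pi)\leq\sum_zk_z\leq n$, and $H_{\pi^\vee}=-H_\pi$.
\item If $I(\sigma)$ is a summand of \eqref{gps}, then $H^\circ_\sigma=H_{\delta_0}$. This profile has length $\frac12\dim W_0$.
\item Consider the $\sigma\in\Irr(G)$ with $\Lambda_\sigma=\Lambda$. A reduced $\Lambda$-profile of length $n$ is the profile of exactly one of them, a discrete series. A reduced $\Lambda$-profile of smaller length is the profile of infinitely many tempered ones.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the definition and (L3). For (2), adding $\rho\oplus\rho^\vee$ changes each $k_z$ with $z>0$ by an even number. It therefore changes neither the jumps nor their signs.

For (3), let $z_1,\dots,z_l$ be the jumps in $(0,\infty)$. Take $\bigoplus_iD_{z_i}$, and add $\sgn^l$ if $\Lambda=\BZ$. Then add $n-l$ summands $\chi\oplus\chi^{-1}$, where each $\chi$ is any unitary character with $\chi^2\neq1$. By (L1), exactly one member of this packet has the prescribed signs. If $l=n$, no other parameter is possible.
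\end{proof}

Let $H$ be a $\Lambda$-profile and $H'$ a $(\Lambda+\frac d2)$-profile. We write
\[
H\prec_VH'\qquad\text{if}\qquad H'(t')-H(t)\subset[-q,p]\ \text{ whenever }|t-t'|<d/2.
\]
So \eqref{ineq} reads $-H_\pi\prec_VH_{\pi'}$. Choosing an intermediate point shows that
\begin{equation}\label{trans}
H\prec_VH'\prec_{V'}H''\quad\Longrightarrow\quad H\prec_{V\oplus V'}H''.
\end{equation}
When $d=1$, it suffices to test the condition for $t=t'$. Indeed, if $|t-t'|<\frac12$, the segment joining $t$ and $t'$ contains at most one point of $\frac12\BZ$. Let $u$ be that point, or $u=t$ if there is none. Then $H(t)\subset H(u)$ and $H'(t')\subset H'(u)$.

\section{Local Gan--Gross--Prasad conjecture}\label{sec:GGP}

In this section we state the known results for scalar index and put them in a form that can be iterated.

\subsection{The case of scalar index}

\begin{thm}[\cite{CCZ,Ch}]\label{known}
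\begin{enumerate}
\item Let $\pi\in\Irr(G)$ factor through $\Sp(W)$ and let $\pi'\in\Irr(G)$ be genuine. Denote their L-parameters by $N$ and $M$. Then $m_+(I(\pi)\boxtimes I(\pi'))\leq1$. Equality holds exactly when, on all basis elements,
\begin{equation}\label{recipe}
\eta_{\pi'}(a_x)=\varepsilon\big(D_x\otimes(N\oplus1),\psi\big),\qquad\eta_\pi(a_y)=(-1)^n\,\varepsilon(M\otimes D_y,\psi).
\end{equation}
\item Let $d=1$. Take L-packets of $G$ and $G'$, exactly one of them genuine. Their product contains a pair with $m^\J_V(I(\pi)\boxtimes I(\pi'))\neq0$.
\end{enumerate}
\end{thm}

For tempered parameters, (1) is the main theorem of \cite{CCZ}. With the reduction in \cite{Ch}, it gives both statements for generic parameters. By \cite[Theorem A]{Ch}, the multiplicity of two standard modules depends only on the tempered parts of their Langlands data. The same holds for \eqref{recipe}, as the computation below shows. One may therefore replace the non-tempered parts by characters in general position, which gives the stated form.

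\subsection{Reformulation in terms of profiles}
Let $c_{\epsilon_1\dots\epsilon_d}(\pi,\pi')$ be the number of sequences in Theorem~\ref{main}(1). Thus $c_\epsilon(\pi,\pi')$ is $1$ if $-H_\pi\prec_\epsilon H_{\pi'}$, and $0$ otherwise. For $d\geq2$ we have
\begin{equation}\label{rec}
c_{\epsilon_1\dots\epsilon_d}(\pi,\pi')=\sum_\sigma c_{\epsilon_1}(\pi,\sigma)\,c_{\epsilon_2\dots\epsilon_d}(\sigma^\vee,\pi'),
\end{equation}
where $\sigma$ runs over the tempered members of $\Irr(G)$ with $\Lambda_\sigma=\Lambda_\pi+\frac12$.

\begin{pro}\label{scalar}
If $\Lambda_\pi\neq\Lambda_{\pi'}$, then $m_\epsilon(I(\pi)\boxtimes I(\pi'))=c_\epsilon(\pi,\pi')$.
\end{pro}

\begin{proof}
By the MVW-involution and symmetry, we may assume that $\epsilon=+1$ and that $\pi'$ is genuine. Let $x$ range over $\frac12+\BN$ and $y$ over $\BN$. The symbols $k_x,s_x$ refer to $\pi'$, and $k_y,s_y$ refer to $\pi$.

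We have $\varepsilon(D_x,\psi)=(-1)^{x+1/2}$ and $D_x\otimes D_y=D_{x+y}\oplus D_{|x-y|}$. So $\varepsilon(D_x\otimes D_y,\psi)$ is $1$ for $x>y$ and $-1$ for $x<y$. We also have $\varepsilon(\rho\oplus\rho^\vee,\psi)=\det\rho(-1)$ for any $\rho$. Now $N\oplus1$ is the sum of $\bigoplus_{y>0}k_yD_y$, an even number of characters $1$ or $\sgn$, and some $\rho\oplus\rho^\vee$. Likewise $M=\bigoplus_xk_xD_x\oplus\rho'\oplus\rho'^\vee$, with $n=\sum_xk_x+\dim\rho'$. Hence \eqref{recipe} becomes
\[
\eta_{\pi'}(a_x)=(-1)^{\sum_{y>x}k_y},\qquad
\eta_\pi(a_y)=(-1)^{n+\dim\rho'+\sum_{x<y}k_x}=(-1)^{\sum_{x>y}k_x}.
\]
Put $\kappa(t)=\sum_{z>t}k_z$, the sum being over $z\in\frac12\BN$. Then \eqref{recipe} says that
\begin{equation}\label{alternate}
s_z=(-1)^{\kappa(z)}\qquad\text{whenever }k_z>0.
\end{equation}

Let $h=h_\pi+h_{\pi'}$, so that $h\equiv\kappa\pmod2$. The relation $-H_\pi\prec_+H_{\pi'}$ says that $h$ takes values in $\{0,1\}$, and that $h(z)+s_z\in\{0,1\}$ whenever $k_z>0$. This forces \eqref{alternate}. The converse follows by descending induction on $z$.
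\end{proof}

The last paragraph does not use that the two groups have the same rank. It shows that, for fixed L-parameters, exactly one pair of characters satisfies $-H_\pi\prec_\epsilon H_{\pi'}$.

\section{Preliminaries and toolkits}\label{sec:tools}

In this section $\omega$ is $\omega_\psi$ or $\ov\omega_\psi$, and $\CF$ is its space of $K$-finite vectors. For a finite-dimensional $K$-module $\tau$, put $\CP_\tau=U(\Fg)\otimes_{U(\Fk)}\tau$.

\subsection{Finiteness over the center}
Consider the space of coinvariants
\[
\CM_{\tau,\tau'}=(\CP_\tau\otimes\CF\otimes\CP_{\tau'})_\Fg\cong(\CP_\tau\otimes\CF\otimes\tau')_K.
\]
It is a module over $\CZ=Z\otimes Z$, acting on $\CP_\tau$ and $\CP_{\tau'}$. The antipode is trivial on $Z$. So on the right hand side, the second copy of $Z$ acts through the diagonal action on $\CP_\tau\otimes\CF$.

\begin{lem}\label{finite}
The $\CZ$-module $\CM_{\tau,\tau'}$ is finitely generated and torsion-free, of rank at most $\dim\tau\cdot\dim\tau'$.
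\end{lem}

\begin{proof}
Realize $\CF$ as the polynomials in $v\in\BC^n$. Filter $\CP_\tau\otimes\CF$ by giving $\Fp$ degree $2$ and the coordinates of $v$ degree $1$. Identify $\Fp^*$ with the matrices $\left(\begin{smallmatrix}0&a\\b&0\end{smallmatrix}\right)$, where $a$ and $b$ are symmetric. Then $\mathrm{gr}\,\CM_{\tau,\tau'}$ is a module of polynomial covariants for the action
\[
g\cdot(a,b,v)=(ga\,{}^tg,\ {}^tg^{-1}bg^{-1},\ gv)
\]
of $\GL_n(\BC)$, with values in a space of dimension at most $\dim\tau\cdot\dim\tau'$.

The filtration is preserved by $\Fk$. On $\CF$, one half of $\Fp$ acts by multiplication by quadrics, and the other half lowers degrees. Hence, after scaling $v$, the standard generators of the two copies of $Z$ act on the graded module by the coefficients in $u$ of
\[
\det(1-uab)\quad\text{and}\quad\det\big(1-u(a+v\,{}^tv)b\big)=\det(1-uab)\big(1-u\,{}^tv\,b(1-uab)^{-1}v\big).
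\]
By the first fundamental theorem, the ring $R$ of invariants is generated by the functions $\mathrm{tr}\,(ab)^k$ and ${}^tv\,b(ab)^kv$. So it is generated by these $2n$ coefficients.

A generic triple can be brought to the form $b=1$, $a=\mathrm{diag}(a_i)$. The coefficients then determine the pairs $(a_i,v_i^2)$ up to order, and these pairs can be chosen freely. Thus $R\cong\mathrm{gr}\,\CZ$, and $R$ separates generic orbits. In particular its fraction field is the field of rational invariants.

The module of covariants is finitely generated and torsion-free over $R$. A minimal linear relation among covariants over the rational functions can be normalized to have invariant coefficients. This gives the bound on the rank. All three properties pass from the graded module to $\CM_{\tau,\tau'}$.
\end{proof}

\subsection{An open orbit integral}
We realize principal series as spaces of functions on $K$. The following integral is of the type used in \cite{LS,Ch}.

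\begin{lem}\label{family}
Let $\chi,\chi'$ be characters of $M_0$, exactly one of them genuine. There is a meromorphic family $L(s)$, where $s=(\lambda,\lambda')\in\BC^{2n}$, of continuous $G$-invariant forms on
\[
\Ind_{P_0}^G(\chi e^\lambda)\hot\Ind_{P_0}^G(\chi'e^{\lambda'})\hot\omega,
\]
which is not identically zero. Near any point, a non-zero polynomial multiple of it is holomorphic.
\end{lem}

\begin{proof}
Use the Schr\"odinger model $\CS(\BR^n)$, and let $w_0\in K$ represent the longest Weyl element. Put
\begin{align*}
L(s)(f,f',\varphi)&=\int_Gf(g)f'(w_0g)\,(g\varphi)(1,\dots,1)\,dg\\
&=\int_Kf(k)\int_{N_0}\int_{\BR^n_{>0}}f'(w_0uk)\,(uk\varphi)(x)\prod_ix_i^{\lambda_i-\lambda'_i-1/2}\,dx\,du\,dk.
\end{align*}
For $u\in N_0$ we have $(u\varphi)(x)=e^{i\theta(u,x)}\varphi(x\bar u)$. Here $\theta$ is a real polynomial and $\bar u$ is the $\GL_n$-component of $u$. Change variables to $y=x\bar u$ and to the $K$-component $k_1$ of $w_0u$. Then $k_1$ runs over a connected component of the big cell $\{\Delta_1\cdots\Delta_n\neq0\}$ of $K$, where the $\Delta_j$ are the corner minors. The entries of $u$ are regular functions on the big cell, and
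\[
f'(w_0uk)\,du=\prod_j|\Delta_j(k_1)|^{\langle\lambda',\alpha_j^\vee\rangle-1}f'(k_1k)\,dk_1,
\]
where the $\alpha_j$ are the simple roots.

Clear the denominators of the $x_i$ by an even power of $\prod_j\Delta_j$. The inner integral becomes the value, on $f'(k_1k)(k\varphi)(y)$, of a distribution on $K\times\BR^n$ of the form
\[
T(t)=1_\Omega\,e^{i\theta}\prod_{j=1}^{2n}|Q_j|^{t_j}.
\]
The $Q_j$ are real polynomials, and $\theta$ is regular where $Q=\prod_jQ_j\neq0$. The set $\Omega$ is a union of components of $\{Q\neq0\}$. The parameter $t$ is an invertible affine function of $s$. If all $\mathrm{Re}\,t_j>0$, the integral converges absolutely and defines a continuous invariant form.

The $D$-module $\BC(t)[K\times\BR^n][Q^{-1}]\,e^{i\theta}\prod_jQ_j^{t_j}$ is holonomic, hence of finite length. As in \cite{Be}, this yields an identity $b(t)T(t)=D(t)T(t_1+2,\dots,t_{2n}+2)$ when all $\mathrm{Re}\,t_j$ are large. Here $b\neq0$ is a polynomial, and $D(t)$ is an algebraic differential operator depending polynomially on $t$. The identity continues $T$ meromorphically as a tempered distribution. This continues $L$, and invariance persists.

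In the range of convergence, $L(s)$ is an integral over the open orbit $M_0A_0\backslash G$ in $(P_0\backslash G)^2$. Taking $f$ and $f'$ with small supports, we see that it is non-zero provided the inner integral over $M_0A_0$ is non-zero for some $\varphi$. The stabilizer of $(1,\dots,1)$ in $M_0A_0$ is the kernel of $G\to\Sp(W)$, and the integrand is invariant under it by our hypothesis on $\chi,\chi'$. So a bump function $\varphi$ at $(1,\dots,1)$ will do.
\end{proof}

\subsection{Continuity for scalar index}

\begin{pro}\label{auto}
Let $X,X'$ be standard modules, exactly one of them genuine. Every $\Fg$-invariant form $\ell$ on $X\otimes X'\otimes\CF$ extends continuously to $X\hot X'\hot\omega$.
\end{pro}

\begin{proof}
Choose finite-dimensional $K$-submodules $\tau,\tau'$ which generate $X,X'$. Put $\CM=\CM_{\tau,\tau'}$ and $r=\dim\tau\cdot\dim\tau'$. Let $\Fm\subset\CZ$ be the maximal ideal given by the infinitesimal characters. Then $\ell$ pulls back to a form on $\CM/\Fm\CM$. Choose $s_0\in\BC^{2n}$ above $\Fm$ under the Harish-Chandra isomorphism. Let $\CO$ be the ring of formal power series at $s_0$, with maximal ideal $\Fq$ and fraction field $\mathbb K$. It is a finite extension of the $\Fm$-adic completion $\wh\CZ$.

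Write $\tau|_{M_0}=\bigoplus_i\chi_i$ and $\tau'|_{M_0}=\bigoplus_j\chi'_j$. Frobenius reciprocity gives a map, polynomial in $s$,
\[
\iota(s):\CP_\tau\boxtimes\CP_{\tau'}\longrightarrow J(s)=\bigoplus_{i,j}\Ind_{P_0}^G(\chi_ie^\lambda)\boxtimes\Ind_{P_0}^G(\chi'_je^{\lambda'}).
\]
For regular imaginary $\lambda$, the principal series attached to distinct $\chi$ are irreducible and inequivalent \cite{Br}. The components of $\iota(s)$ with isomorphic targets are linearly independent. So $\iota(s)$ is surjective for regular imaginary $s$.

Let $L_{ij}(s)$ be the forms of Lemma~\ref{family}, made holomorphic at $s_0$. Composing them with $\iota(s)$ gives a $\CZ$-linear map $\Phi:\CM\to\CO^r$. For generic imaginary $s$, the $r$ composites are linearly independent. Hence some $r\times r$ minor is a non-zero meromorphic function, and $\mathbb K\otimes_\CZ\CM\to\mathbb K^r$ is surjective. By Lemma~\ref{finite} it is bijective.

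The same lemma shows that $\CM$ embeds in a free module of finite rank. Therefore $\wh\CZ\otimes_\CZ\CM$ embeds in $\mathbb K\otimes_\CZ\CM$, and hence in $\CO^r$. The Artin--Rees lemma now gives $k$ with $\Phi^{-1}(\Fq^k\CO^r)\subset\Fm\CM$. Thus $\ell=\partial\circ\Phi$ for a linear form $\partial$ on $(\CO/\Fq^k)^r$.

Let $J$ be the space of jets modulo $\Fq^k$ of sections of the family $J(s)$. It is a Casselman--Wallach representation of $G\times G$. The $L_{ij}$ and $\partial$ define a continuous form $\ell'$ on $J\hot\omega$. Let $Y$ be the image of $\CP_\tau\boxtimes\CP_{\tau'}$ in $(X\boxtimes X')\oplus J$. It is a Harish-Chandra module which maps onto $X\boxtimes X'$, say with kernel $Y_0$. The pullbacks of $\ell$ and $\ell'$ to $Y\otimes\CF$ agree. So the former extends continuously to $Y\hot\omega$, and the extension vanishes on $Y_0\hot\omega$. By exactness of globalization it descends to $X\hot X'\hot\omega$.
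\end{proof}

\subsection{Maps from standard modules}
For a standard parabolic subgroup $P=LU$, write $L={}^0L\times A_L$ and $\Fa_L=\mathrm{Lie}\,A_L$. Let $r_P(Y)$ be $Y/\Fu Y$ twisted by the inverse square root of the modulus character. This functor is right exact and left adjoint to $\Ind_P^G$. It takes non-zero Harish-Chandra modules to non-zero Harish-Chandra modules.

The \emph{exponents} of a Harish-Chandra module of $G$ or $L$ are the real parts of the weights of $A_0$ on its minimal Jacquet module. We identify $\mathrm{Lie}\,A_0$ with its dual by the standard inner product. We use two classical facts; see \cite[Ch.~IV]{BW}, \cite[Chs.~4--5]{Wa} and \cite{Mi}.
\begin{itemize}
\item[(E1)] If $\xi$ is an exponent of an irreducible module with Langlands exponent $\nu$, then $\xi+\nu$ is a non-negative combination of simple roots.
\item[(E2)] A Harish-Chandra module of $L$ is tempered if its exponents are non-negative combinations of the simple roots of $L$. If all the coefficients are positive, its matrix coefficients are square integrable on ${}^0L$. It is then a direct sum of discrete series of ${}^0L$, so each of its $L$-constituents is a quotient.
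\end{itemize}

\begin{lem}\label{pairing}
Let $C$ be a Harish-Chandra module which is not a direct sum of discrete series. Then there are $\sigma_1,\sigma_2\in\Irr(G)$ and non-zero maps
\[
I(\sigma_1)\longrightarrow C^\vee,\qquad I(\sigma_2)\longrightarrow C
\]
such that $H^\circ_{\sigma_1}=-H^\circ_{\sigma_2}$ has length less than $n$.
\end{lem}

\begin{proof}
Consider the triples $(P,\delta,\nu)$ as in \eqref{gps} for which some constituent of $C$ is a quotient of $\Ind_P^G(\delta e^\nu)$. Choose one with $\|\nu\|$ maximal and, subject to this, with $\dim\Fa_L$ maximal. Let $\sigma$ be the corresponding constituent, and put $Y=C^\vee$.

Let $\xi$ be an exponent of a subquotient of $Y$. Contragredients have the same Langlands exponent. So right exactness and (E1) give $\langle\xi,x\rangle\geq-\|\nu\|\|x\|$ for dominant $x$. Apply this to $\nu+tx$ and let $t\to0^+$. We obtain:
\begin{equation}\label{cone}
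\text{if $\langle\xi,\nu\rangle\leq-\|\nu\|^2$, then $\xi+\nu$ is a non-negative combination of simple roots.}
\end{equation}
For a standard $P'=L'U'\subset P$, let $T_{P'}$ be the summand of $r_{P'}$ on which the weights of $\Fa_{L'}$ have real part $-\nu$. By \eqref{cone} and (E2), the module $T_{P'}(Y_1)e^\nu$ is tempered for every subquotient $Y_1$ of $Y$.

Suppose that $T_{P'}(Y)\neq0$ for some $P'\subsetneq P$. Then $T_{P'}(\sigma'^\vee)\neq0$ for a constituent $\sigma'$ of $C$. By Frobenius reciprocity, $\sigma'$ is a quotient of $\Ind_{P'}^G(\tau e^\nu)$ with $\tau$ irreducible and tempered. This contradicts the maximality of $\dim\Fa_L$. It follows that all the coefficients of the exponents of $T_P(Y)e^\nu$ are positive. By (E2), every constituent of $T_P(Y)$ is a quotient. Moreover $P\neq G$, by our hypothesis on $C$.

We claim that $\delta^\vee e^{-\nu}$ is a constituent of $T_P(Y)$. It is a quotient of $r_P(Y')$ for a submodule $Y'\subset Y$ which maps onto $\sigma^\vee$. The module $Y$ is finitely generated over the nilpotent algebra $\mathrm{Lie}\,N_0$, in which $\Fu$ is an ideal. The Artin--Rees property \cite{Mc} gives $Y'\cap\Fu^kY\subset\Fu Y'$ for some $k$. Hence $\delta^\vee e^{-\nu}$ is a constituent of $\Fu^{\otimes j}\otimes r_P(Y)$ for some $j<k$. If $j>0$, then $Y$ has an exponent whose restriction to $\Fa_L$ is $-\nu-\beta$, with $\beta$ a non-empty sum of roots in $\Fu$. This contradicts \eqref{cone}, and proves the claim.

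Frobenius reciprocity and duality now give a non-zero map $\Ind_P^G(\delta e^\nu)\to C$. The constituents of $C^\vee$ are the MVW-images of those of $C$. So the MVW-image of our triple is maximal for $C^\vee$, and the same argument maps $\Ind_P^G(\delta e^\nu)^{\mathrm{MVW}}$ non-trivially to $C^\vee$. Restrict both maps to suitable standard summands, and apply Lemma~\ref{profiles}(1),(2).
\end{proof}

\section{Upper bound for the Fourier--Jacobi multiplicity}\label{sec:upper}

This section proves one inequality in the multiplicity formula. The other is left to the next section.

\subsection{Desideratum I: the upper bound}
Let $\CF_j$ be the space of $K$-finite vectors of $\ov\omega_{\epsilon_j}$. For Harish-Chandra modules $X,X'$ put
\[
X_j=X\otimes\CF_1\otimes\dots\otimes\CF_j,\qquad\CH=(X_d\otimes X')_\Fg,\qquad a_{\epsilon_1\dots\epsilon_d}(X,X')=\dim\CH.
\]
By density, $m_V(X\boxtimes X')\leq a_{\epsilon_1\dots\epsilon_d}(X,X')$. We shall prove the following.

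\begin{thm}\label{upper}
If $\Lambda_{\pi'}=\Lambda_\pi+\frac d2$, then $a_{\epsilon_1\dots\epsilon_d}(I(\pi),I(\pi'))\leq c_{\epsilon_1\dots\epsilon_d}(\pi,\pi')$.
\end{thm}

A linear form on $\CH$ is an invariant pairing between $X_1$ and $X^\sharp=\CF_2\otimes\dots\otimes\CF_d\otimes X'$. We say that it has \emph{finite type} if the quotient of $X_1$ by the kernel of the pairing has finite length. The key point is that there are enough such forms.

\begin{pro}\label{separate}
The forms of finite type separate the points of $\CH$.
\end{pro}

We first deduce the theorem, and prove the proposition in the next subsection.

\begin{proof}[Proof of Theorem~\ref{upper}]
For $d=1$, combine Propositions~\ref{scalar} and~\ref{auto}. Let $d\geq2$ and argue by induction. We may assume that $c=c_{\epsilon_1\dots\epsilon_d}(\pi,\pi')$ is finite. Take $X=I(\pi)$ and $X'=I(\pi')$. Let $\ell$ be a form of finite type, and let $C$ be the corresponding quotient of $X_1$. The induced map $X^\sharp\to C^\vee$ is surjective, since its image has zero annihilator in $C$.

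Suppose that $C$ is not a direct sum of discrete series, and take $\sigma_1,\sigma_2$ as in Lemma~\ref{pairing}. We obtain non-zero invariant forms on $X_1\otimes I(\sigma_1)$ and on $I(\sigma_2)\otimes X^\sharp$. By induction,
\[
c_{\epsilon_1}(\pi,\sigma_1)\neq0\qquad\text{and}\qquad c_{\epsilon_2\dots\epsilon_d}(\sigma_2,\pi')\neq0.
\]
By Lemma~\ref{profiles}(3), infinitely many tempered $\sigma$ with $\Lambda_\sigma=\Lambda_{\sigma_1}$ satisfy $H_\sigma=H^\circ_{\sigma_1}$. They also satisfy $H_{\sigma^\vee}=H^\circ_{\sigma_2}$. Erasing spikes preserves the inclusions in Theorem~\ref{main}(1). So each of these $\sigma$ contributes to \eqref{rec}, contradicting $c<\infty$.

Hence $C$ is a direct sum of discrete series. Therefore $\ell$ is a sum of composites $X_1\otimes X^\sharp\to\sigma^\vee\otimes X^\sharp\to\BC$, with $\sigma$ a discrete series. By induction and \eqref{rec}, all such composites together span a space of dimension at most
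\[
\sum_{\sigma\text{ discrete}}a_{\epsilon_1}(I(\pi),\sigma)\,a_{\epsilon_2\dots\epsilon_d}(\sigma^\vee,I(\pi'))\leq c.
\]
This space separates the points of $\CH$, by Proposition~\ref{separate}. So $\dim\CH\leq c$.
\end{proof}

\subsection{Reduction to intermediate modules of finite length}

\begin{proof}[Proof of Proposition~\ref{separate}]
For $0\leq j\leq d$, let $Z_j$ be a copy of $Z$ acting through the diagonal action on $X_j$, where $X_0=X$. The commutative algebra $R_j=Z_0\otimes\dots\otimes Z_j$ acts on $X_j$ by $\Fg$-endomorphisms. So $R_d$ acts on $\CH$. Fix a maximal ideal $\Fm$ of $R_d$. Let $S_j$ be the localization of $R_j$ at $\Fm\cap R_j$, and put $Y_j=S_j\otimes_{R_j}X_j$. We claim that:
\begin{itemize}
\item[(a)] each $K$-isotypic component of $Y_j$ is finitely generated over $S_j$;
\item[(b)] $Y_j$ is a quotient of $S_j\otimes_{Z_j}\CP_\tau$ for some finite-dimensional $\tau$.
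\end{itemize}

Statement (a) is clear for $j=0$. Assume (a) for some $j$. The reduction of $Y_j$ modulo the maximal ideal of $S_j$ is admissible and has an infinitesimal character. It therefore has finite length, and is generated by finitely many $K$-types. Nakayama's lemma, applied to each isotypic component, gives (b).

Assume (b) for some $j<d$. For every $\tau'$, the module $(Y_j\otimes\CF_{j+1}\otimes\tau')_K$ is a quotient of $S_j\otimes_{Z_j}\CM_{\tau,\tau'}$. By Lemma~\ref{finite} it is finitely generated over $S_j\otimes Z_{j+1}$. Localizing gives (a) for $j+1$, and the claim follows.

If $\tau'$ generates $X'$, then $\CH$ is a quotient of $(X_d\otimes\tau')_K$. So $\CH_\Fm$ is finitely generated over $S_d$, for every $\Fm$. Let $x\in\CH$ be non-zero. By Krull's intersection theorem, there are $\Fm$ and $k$ with $x\notin\Fm^k\CH$. Choose a form $\ell$ on $\CH/\Fm^k\CH$ with $\ell(x)\neq0$. The kernel in $X_1$ of the pairing $\ell$ contains $(\Fm\cap R_1)^kX_1$. By (a), the quotient is admissible and $Z$-finite. So $\ell$ has finite type.
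\end{proof}

\section{Existence of the Fourier--Jacobi model}\label{sec:exist}

In this section we construct the models and complete the proofs of Theorems~\ref{main} and~\ref{mainJ}.

\subsection{Desideratum II: existence}

\begin{thm}\label{exist}
Suppose that $\Lambda_{\pi'}=\Lambda_\pi+\frac d2$. Then $m_V(I(\pi)\boxtimes I(\pi'))\geq c_{\epsilon_1\dots\epsilon_d}(\pi,\pi')$. The right hand side is non-zero if and only if $-H_\pi\prec_VH_{\pi'}$.
\end{thm}

The point of the second assertion is to find intermediate profiles which are short enough to come from representations of $G$. They are provided by the next proposition, proved in \S\ref{sec:interp}.

\begin{pro}\label{interp}
Let $d\geq2$ and $p\geq1$, and let $V'$ have signature $(p-1,q)$. If $H\prec_VH'$, there is a reduced profile $F$ such that
\[
H\prec_+F\prec_{V'}H'\qquad\text{and}\qquad d\cdot l(F)\leq(d-1)\,l(H)+l(H')+q.
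\]
\end{pro}

\begin{cor}\label{chain}
Let $e\in\{0,1\}$ and $n_0\in\BN$. Suppose that $H_0\prec_VH_d$, with $l(H_0)\leq n_0$ and $l(H_d)\leq n_0+ed$. Then there are reduced profiles $H_1,\dots,H_{d-1}$ such that $H_{j-1}\prec_{\epsilon_j}H_j$ and $l(H_j)\leq n_0+ej$ for all $j$.
\end{cor}

\begin{proof}
Let $d\geq2$. After negating the profiles and the signs if necessary, we may assume that $\epsilon_1=+1$. The proposition gives $H_1$ with $l(H_1)\leq n_0+e+q/d$. As $q<d$, this means $l(H_1)\leq n_0+e$. Now use induction on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
For $d=1$ this is Proposition~\ref{scalar}. Let $d\geq2$ and write $V=\langle\epsilon_1\rangle\oplus V'$. Take a finite set $S$ of tempered $\sigma$ with $c_{\epsilon_1}(\pi,\sigma)=1$. Proposition~\ref{scalar} gives a continuous map
\[
I(\pi)\hot\ov\omega_{\epsilon_1}\longrightarrow\bigoplus_{\sigma\in S}\sigma^\vee
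\]
with all components non-zero. Its image is dense, because the summands are irreducible and inequivalent. Composing with it shows that
\[
m_V(I(\pi)\boxtimes I(\pi'))\geq\sum_{\sigma\in S}m_{V'}(\sigma^\vee\boxtimes I(\pi')).
\]
The first assertion follows from \eqref{rec} by induction. In the second, necessity is \eqref{trans}. Sufficiency follows from Corollary~\ref{chain} with $e=0$ and $n_0=n$, together with Lemma~\ref{profiles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts (1) and (2) follow from Theorems~\ref{upper} and~\ref{exist}. For (3), suppose first that $V$ is definite. By the MVW-involution we may take $q=0$. If $\sum_zk_z<n$ for $\pi$ or $\pi'$, then Proposition~\ref{interp} gives a first step of length less than $n$, and Corollary~\ref{chain} completes it to a chain. By Lemma~\ref{profiles}(3), $m=\infty$.

Now let $V$ be indefinite, and order the signs so that $(\epsilon_1,\epsilon_2)=(+1,-1)$. By (1) it suffices to treat $d=2$. Put $H_0=-H_\pi$ and $H_2=H_{\pi'}$. If both vanish, we may take $H_1=0$, which has length less than $n$. Otherwise, let $z\geq0$ be the largest point at which one of them differs from $\{0\}$. By the MVW-involution we may assume that $1\in H_0(z)\cup H_2(z)$. Choose a reduced $H_1$ of length at most $n$ with $H_0\prec_+H_1\prec_-H_2$. Then $H_1(z)=\{1\}$. For any $y\in z+\frac12+\BN$, redefine $H_1$ to be $1$ for $z\leq|t|<y$ and $0$ for $|t|>y$. Both relations persist, and the length does not increase. So again $m=\infty$.
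\end{proof}

\subsection{Interpolation of profiles}\label{sec:interp}

\begin{proof}[Proof of Proposition~\ref{interp}]
Let $H$ be a $\Lambda$-profile, and put $\Lambda'=\Lambda+\frac d2$. For $z\in\Lambda$, the interval $J_z=(z-\frac d2,z+\frac d2)$ contains $d-1$ points of $\Lambda'$. Hence the set $B_z=\bigcup_{t\in J_z}H'(t)$ has diameter at most $d-1$. We shall construct an even, finitely supported function $g:\Lambda\to\BZ$ such that
\begin{equation}\label{g}
g(z)-H(z)\subset\{0,1\},\qquad B_z-g(z)\subset[-q,p-1].
\end{equation}
The first condition implies $|g(z+1)-g(z)|\leq1$. So $g$ is the restriction to $\Lambda$ of a reduced $(\Lambda+\frac12)$-profile $F$, and \eqref{g} gives $H\prec_+F\prec_{V'}H'$.

By hypothesis $B_z-H(z)\subset[-q,p]$. We divide the points $z\in\Lambda$ into four types:
\begin{itemize}
\item type $0$: $H(z)=\{c,c+1\}$, and we put $g(z)=c+1$;
\item type $+$: $H(z)=\{c\}$ and $\max B_z=c+p$, and we put $g(z)=c+1$;
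\item type $-$: $H(z)=\{c\}$ and $\min B_z=c-q$, and we put $g(z)=c$;
\item free: $H(z)=\{c\}$ and $B_z\subset[c-q+1,c+p-1]$.
\end{itemize}
By the bound on the diameter, these cases are disjoint, and \eqref{g} holds in the first three. At a free point, both $c$ and $c+1$ satisfy \eqref{g}. There we let $g(z)$ be the value at the first non-free point met when moving away from the origin, or $0$ if there is none. This value lies in $\{c,c+1\}$, because $H$ is constant along a run of free points.

Let $z_1<\dots<z_r$ be the non-free points in a sufficiently large symmetric interval. For a sequence $(x_i)$, let $\mathrm{var}(x_i)$ be the total variation of $(0,x_1,\dots,x_r,0)$. By construction,
\[
2l(F)=\mathrm{var}(g(z_i)).
\]

Consider the pairs $(t,b)$ with $t\in\Lambda'$ and $b\in H'(t)$. Order them by $t$, and for equal $t$ put first the value which $H'$ takes just to the left of $t$. Let $\Sigma_i$ be the set of pairs with $t\in J_{z_i}$. These sets are intervals whose endpoints increase with $i$, and every element of $B_{z_i}$ occurs in $\Sigma_i$. If $z_i$ has type $+$, let $w_i$ be the first pair in $\Sigma_i$ with value $\max B_{z_i}$. If it has type $-$, use $\min B_{z_i}$ instead.

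We claim that $w_i\leq w_j$ whenever $i<j$ and both are defined. If not, both pairs lie in $\Sigma_i\cap\Sigma_j$. If the types agree, the two values are then equal, contrary to the minimality of $w_i$. If the types differ, the two values differ by at least $d-(z_j-z_i)$. But $J_{z_i}\cap J_{z_j}$ contains only $d-1-(z_j-z_i)$ points of $\Lambda'$, so this is impossible too.

If $z_i$ has type $0$, let $w_i$ be the largest among $\min\Sigma_i$ and the $w_j$ with $j<i$ of type $\pm$. Then $w_i\in\Sigma_i$, and the whole sequence $(w_i)$ is non-decreasing. Its values $\beta_i$ therefore satisfy $\mathrm{var}(\beta_i)\leq2l(H')$. Define real numbers $\alpha_i$ by
\[
d\cdot g(z_i)=(d-1)\alpha_i+\beta_i+q.
\]
For types $\pm$ we find $\alpha_i=c$. For type $0$ we have $c+1\leq\beta_i+q\leq c+d$, and so $c\leq\alpha_i\leq c+1$. Thus $\alpha_i$ lies in the convex hull of $H(z_i)$, which gives $\mathrm{var}(\alpha_i)\leq2l(H)$. We conclude that
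\[
2d\cdot l(F)\leq2(d-1)\,l(H)+2l(H')+2q.\qedhere
\]
\end{proof}

\subsection{Fourier--Jacobi coefficients of matrix index}

\begin{proof}[Proof of Theorem~\ref{mainJ}]
We begin with necessity, following the integral method of \cite{LS}. Let $P_E\subset G$ be the stabilizer of $E$. In the mixed model, $\ov\omega_V$ is a space of vector-valued Schwartz functions on $\Hom(E,V)$. The group $G'\ltimes U_E$ acts pointwise, and the fiber at an isomorphism $x_0$ is $\ov\omega^\J_V$. The cover of $\GL(E)$ acts by right translation times a character.

Let $\ell\neq0$ be a continuous invariant form on $I(\pi)\hot I(\pi')\hot\ov\omega^\J_V$. For $v\in I(\pi)$, $f\in|\det|^s\rtimes I(\pi')$ and $\varphi\in\ov\omega_V$, consider
\[
\int_{G'U_E\backslash G}\ell\big(gv,\,f(g),\,(g\varphi)(x_0)\big)\,dg.
\]
By the Iwasawa decomposition, this is an integral over $(a,k)\in\GL(E)\times K$. Moderate growth bounds the contribution of $av$ by a power of $(1+\|a\|)(1+|\det a|^{-1})$, while $(k\varphi)(x_0a)$ decreases rapidly in $\|a\|$. So for large real $s$ the integral converges absolutely, and defines a continuous $G$-invariant form. The inner integral at $k=1$ is non-zero for suitable $v$, $f(1)$ and $\varphi$ concentrated near $x_0$. Taking $f$ supported near $P_E$, we see that the form is non-zero.

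For large $s$, the representation $|\det|^s\rtimes I(\pi')$ is a quotient of the standard module
\[
I(\pi'')=|\cdot|^{s+\frac{d-1}2}\times\dots\times|\cdot|^{s-\frac{d-1}2}\rtimes I(\pi'),
\]
and $H_{\pi''}=H_{\pi'}$. So Theorem~\ref{main}(2) gives \eqref{ineq}.

\vskip 5pt

We prove sufficiency by induction on $d$. Let $d=1$. By Theorem~\ref{known}(2), some pair in the packets of $\pi$ and $\pi'$ has a non-zero model. It satisfies \eqref{ineq}, by what we have just proved. By the remark after Proposition~\ref{scalar}, it is the pair $(\pi,\pi')$.

Let $d\geq2$, and write $V=V'\oplus\langle\epsilon\rangle$ and $E=E'\oplus\BR e_1$ accordingly. Put $W_1=e_1^\perp/\BR e_1$. Apply Corollary~\ref{chain} to $H_0=-H_{\pi'}$ and $H_d=H_\pi$, with $e=1$ and $n_0=n-d$. By Lemma~\ref{profiles}(3), there is an irreducible tempered representation $\sigma$ of $\Mp(W_1)$ such that
\[
-H_{\pi'}\prec_{V'}H_\sigma\prec_\epsilon H_\pi.
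\]
By induction there is a non-zero invariant form $\ell'$ on $\sigma\hot I(\pi')\hot\ov\omega^\J_{V'}$. The case $d=1$ gives a non-zero model for $I(\pi)\boxtimes\sigma^\vee$. By Sun's equivalence for Jacobi groups \cite[Proposition 4.2]{Su}, used as in \cite[\S6.3]{CCZ}, this model is a non-zero map
\[
T:I(\pi)\longrightarrow\sigma\hot\omega_{\epsilon,W_1}
\]
of representations of $\Mp(W_1)\ltimes\mathrm{Hei}(W_1)$. The target is irreducible, so $T$ has dense image.

We have $U_E=U_{E'}\ltimes\mathrm{Hei}(E'\oplus W')$, with $U_{E'}\subset\Mp(W_1)$. Evaluation at $0$ in the mixed model is a surjection $\mathrm{ev}:\omega_{\epsilon,W_1}\to\omega_{\epsilon,W'}$. It is equivariant for $G'\ltimes U_E$, where $U_{E'}$ and $E'$ act trivially on the target. With this action, $\omega^\J_V=\omega^\J_{V'}\hot\omega_{\epsilon,W'}$. Now compose $(1\otimes\mathrm{ev})\circ T$ with the tensor product of $\ell'$ and the natural pairing between $\omega_{\epsilon,W'}$ and $\ov\omega_{\epsilon,W'}$. The result is a non-zero invariant form on $I(\pi)\hot I(\pi')\hot\ov\omega^\J_V$.
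\end{proof}

\end{document}
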